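\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Zd}{\mathbb Z^d}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}

\begin{document}

\title[The contact process in a static environment]{The contact process in a static environment: strong survival without homogeneity, and the shape theorem}
\author{Claude}
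\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the contact process has no weak survival phase on any graph of bounded degree and polynomial growth, and that complete convergence holds there for all but countably many infection rates. The graph and the symmetric rates, bounded above and below, are otherwise arbitrary. We also prove the shape theorem conjectured by Bramson, Durrett and Schonmann, throughout the interior of the survival region in dimension $d\ge2$, for Bernoulli percolation clusters and for independent two-valued recovery rates. Both results come from a statement on finite graphs: if the infection can travel far, then at a slightly larger rate it lives for a superpolynomial time.
\end{abstract}

\subjclass[2020]{60K35, 60K37, 82B43}
\keywords{Contact process, random environment, strong survival, complete convergence, shape theorem}
\maketitle

\section{Introduction}

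In the contact process, the infected sites of a graph recover spontaneously and infect their neighbors at a rate proportional to a parameter $\lambda$. On $\Zd$, its supercritical phase has been well understood since the work of Bezuidenhout and Grimmett~\cite{BG}. A surviving infection returns to every site forever, its law converges, and it fills a convex set that grows linearly. The proof restarts the process in translated and reflected copies of one box, and so relies on the symmetries of the lattice.

In a random environment these symmetries hold only on average. One such model, due to Linker and Remenik~\cite{LR}, lets the edges open and close at a speed $v$; see also~\cite{HUVV}. Deshayes and Marchand~\cite{DM} showed that any positive speed allows survival at some densities where frozen edges do not. For $v>0$ the environment forgets its past, and the supercritical theory has been extended to this case~\cite{SeS,RS}. The frozen case is harder. The place that the infection reaches is selected by the environment, and the infection must then use the same environment again.

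This paper is about the frozen case. We first show that a weak survival phase is excluded by polynomial volume growth alone, with no transitivity, stationarity or independence. We then prove a shape theorem in independent environments. In the main argument, the symmetries of space are replaced by two symmetries that every static environment keeps: translation and reversal of time.

\section{Model and results}

\subsection{Model}

Fix $M\ge2$. A \emph{network} is a graph with degrees at most $M$, with a weight in $[1/M,M]$ on each site and each edge. Each site $x$ carries recovery marks at rate $w_x$. Each edge $e$ carries arrows at rate $\lambda w_e$ in each direction. We call both kinds of Poisson points \emph{marks}. An \emph{infection path} goes forward in time, avoids recovery marks, and may follow arrows. The process $\xi^A_t$ is the set of sites reached at time $t$ from $A\times\{0\}$. The process \emph{in} a set $Q$ uses only the paths that stay in $Q$. Reversing time and arrows preserves the law of the marks; this is self-duality. See~\cite{Lig} for background.

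\medskip
\noindent\textbf{Arbitrary environments.} Let $G$ be an infinite connected network with a root $o$. It has \emph{polynomial growth} if its balls satisfy $|B(o,n)|\le n^D$ for some $D$ and all large $n$. For finite $A$, set
\[
\rho_\lambda(A)=\P(\xi^A_t\ne\emptyset\text{ for all }t),\qquad
\rho^s_\lambda(A)=\P(o\in\xi^A_t\text{ for arbitrarily large }t).
\]
The second event is \emph{strong survival}. On it, the process almost surely covers each finite set at arbitrarily large times. Let $\lambda_1\le\lambda_2$ be the thresholds at which $\rho_\lambda(o)$ and $\rho^s_\lambda(o)$ become positive. \emph{Complete convergence} means that, for every finite $A$, the law of $\xi^A_t$ converges to $(1-\rho_\lambda(A))\delta_\emptyset+\rho_\lambda(A)\bar\nu$, where $\bar\nu$ is the upper invariant measure.

\medskip
\noindent\textbf{Independent environments.} On $\Zd$ we consider two models with a density $p\in(0,1)$. All weights not specified are equal to $1$.
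\begin{itemize}
\item In the \emph{bond model}, edges are independently open with probability $p$, and closed edges are removed.
\item In the \emph{site model}, the recovery rates are independently $1$ with probability $p$, and a fixed $\Delta>1$ otherwise.
\end{itemize}
Let $\lambda_c(p)$ be the threshold for the survival probability averaged over the environment. It is non-increasing in $p$. We write $H_t=\bigcup_{s\le t}\xi^0_s$.

\subsection{Previous results}

Pemantle~\cite{Pem} discovered that $\lambda_1<\lambda_2$ on regular trees of degree at least four. Salzano and Schonmann~\cite{SS} and Pemantle and Stacey~\cite{PS} showed how irregular the picture can be on inhomogeneous graphs. General bounds on extinction times are known when $\lambda$ exceeds the critical value of $\Z$~\cite{MMVY,SV}, since every long path is then supercritical.

Bramson, Durrett and Schonmann~\cite{BDS} proved that the one-dimensional process in a random environment can survive with sublinear growth. For $d\ge2$ they conjectured linear growth and a shape theorem. Garet and Marchand~\cite{GM} proved the shape theorem and complete convergence when every edge has a rate above a supercritical value for $\Zd$. Yao and Chen~\cite{YC} proved complete convergence for independent rates on a half-space, and left the full space open.

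\subsection{Results and sketch of proof}

\begin{theorem}\label{T1}
Let $G$ be an infinite connected network of polynomial growth. For every finite $A$ and all $\lambda<\lambda'$, we have $\rho_\lambda(A)\le\rho^s_{\lambda'}(A)$. In particular, $\lambda_1=\lambda_2$.
\end{theorem}

\begin{theorem}\label{T2}
On such a network, complete convergence holds at every $\lambda$ where the functions $\lambda\mapsto\rho_\lambda(A)$, $A$ finite, are left-continuous. It therefore holds for all but countably many $\lambda$.
\end{theorem}

These theorems apply to every infinite connected subgraph of $\Zd$, hence to the infinite clusters of any percolation model, however correlated.

\begin{theorem}\label{T3}
Consider the bond model or the site model with $d\ge2$ and $\lambda>\lim_{p'\uparrow p}\lambda_c(p')$. There is a deterministic norm $\mu$ on $\mathbb R^d$ such that, for almost every environment and almost surely on survival, $H_t/t$ converges to $\{\mu\le1\}$ in the Hausdorff distance.
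\end{theorem}

The hypothesis describes the interior of the survival region. For all but countably many $p$ it reads $\lambda>\lambda_c(p)$. We do not treat the boundary of that region, nor do we extend Theorem~\ref{T1} to all graphs of subexponential growth.

In Section~\ref{S3} we show that returns to a set at time scale $t$, even of rather small probability, become almost certain when $\lambda$ is increased. We call such a set a relay. In Section~\ref{S4} we find many disjoint, mutually linked relays along any long crossing. For this we cut the crossings twice, once without looking at the future and once without looking at the past. The first cut provides sites from which the infection can advance, and the second provides sites from which it can come back. Together these relays live very long. This gives Theorems~\ref{T1} and~\ref{T2} in Section~\ref{S5}. In Section~\ref{S6} we link relays across an independent environment, and Section~\ref{S7} deduces Theorem~\ref{T3}.

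Several ideas are borrowed. Sprinkling goes back to~\cite{ACCFR}. Bounding influences by small translations is used in~\cite{DKT}. Comparing a conditioned process with one at a lower parameter is close to Vanneuville's method~\cite{Van}. The exploration in Lemma~\ref{links} is adapted from Grimmett and Marstrand~\cite{GrM}, and Section~\ref{S7} uses the usual scheme of restarts and approximate subadditivity.

\medskip
\noindent\textbf{Conventions.} Fix $\lambda_0>0$, $\alpha\in(0,1/10]$ and $D\ge1$. At \emph{level} $a\in[0,1]$, arrows have rates $\lambda_0e^aw_e$ and recovery marks have rates $e^{-a}w_x$. We write $\P_a$ for the law and $\cL_a$ for the generator. This is a time change of the process with parameter $\lambda_0e^{2a}$, and the levels are coupled monotonically. Constants $c,C$ and the meaning of ``large'' may depend on the fixed parameters, but not on the finite network under consideration. We use the \emph{speed bound}: the probability that some path from a given site makes $\ell$ jumps in a given time interval of length $u$ is at most $(Cu)^\ell/\ell!$. Finally,
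\[
\delta(t)=\exp\Big(-\frac{\log t}{(\log\log t)^2}\Big),\qquad m(L)=\big\lceil\exp\big((\log L)^{1/5}\big)\big\rceil .
\]
Note that $\delta(t)=t^{-o(1)}$ and $\delta(2t)\sim\delta(t)$.

\section{Warm up: making unlikely returns reliable}\label{S3}

In this section $t$ is large, $\delta=\delta(t)$, $\tau=\delta t/10$ and $\kappa=\delta^{10}$. All networks have at most $t^D$ sites.

\begin{defi}
A \emph{$t$-relay} at level $a$ is a network $Q$ with a nonempty set $Y\subset Q$ such that, from each $y\in Y$, the process in $Q$ meets $Y$ during $[\delta t,t]$ with $\P_a$-probability at least $\delta$. It is \emph{linked} to a relay $(Q',Y')$ in a network $W\supset Q\cup Q'$ if, from each $y\in Y$, the process in $W$ meets $Y'$ during $[0,2t]$ with $\P_a$-probability at least $\delta^2$.
\end{defi}

Every relay is linked to itself in $W=Q$.

\begin{prop}\label{relay}
Each $t$-relay $(Q,Y)$ at level $a$ determines an increasing family $\cR$ of configurations with the following properties.
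\begin{enumerate}
\item[(i)] Whether $A\in\cR$ depends only on $A\cap Q$. Moreover $Q\in\cR$ and $\emptyset\notin\cR$.
\item[(ii)] Suppose it is linked in $W$ to a $t'$-relay at level $a$ with family $\cR'$, where $t/2\le t'\le2t$. Then, for every $A\in\cR$, the process in $W$ satisfies
\[
\P_{a+2\alpha}\big(\xi^A_s\in\cR'\text{ for all }s\in[10t,t/\delta]\big)\ge1-\delta .
\]
\end{enumerate}
\end{prop}

\subsection*{First step}
We prove a sharp threshold inequality. Let $(\chi_i)$ be finitely many independent Bernoulli variables with parameters in $[\varpi,1-\varpi]$. Let $f$ take values in $[0,1]$ and be monotone in each $\chi_i$, and set $c_i=|\Cov(f,\chi_i)|$. Talagrand's inequality~\cite{Tal}, in the form of~\cite[Theorem~1]{CEL}, gives
\begin{equation}\label{tal}
\Var f\le C\,\frac{\log(2/\varpi)}{\log(1/\max_ic_i)}\sum_ic_i .
\end{equation}
Indeed, $f$ minus its average over $\chi_i$ has $L^1$ norm $2c_i$ and squared $L^2$ norm at most $c_i$.

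To bound a covariance, suppose that $\theta_1,\dots,\theta_U$ preserve the measure and that the variables $\chi\circ\theta_u$ are independent. Averaging $\Cov(f,\chi)=\Cov(f\circ\theta_u,\chi\circ\theta_u)$ over $u$ gives
\begin{equation}\label{shift}
|\Cov(f,\chi)|\le U^{-1/2}+\frac1U\sum_u\E|f-f\circ\theta_u| .
\end{equation}
In this section $\theta_u$ is the time shift by $u$, and $U=\lfloor\sqrt t\rfloor$.

\begin{lemma}\label{sharp}
Let $\varphi\in[0,1)$, and let $f$ be the indicator of an increasing event determined by the $\xi^A_s$ with $s\in(\varphi+\Z)\cap[1,5t]$. Set $\beta_b(f)=U^{-1}\sum_{u=2}^{U+1}\E_b|f-f\circ\theta_u|$. If $\beta_b(f)\le t^{-1/5}$, then
\[
\frac{d}{db}\E_bf\ge c\,\frac{\log t}{\log\log t}\,\big(\Var_bf-t^{-1}\big).
\]
\end{lemma}

\begin{proof}
By Russo's formula, the derivative $I$ is the expected number of \emph{pivotal} marks, those whose deletion changes $f$.

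Let $J=\lceil\log^2t\rceil$. Divide $[0,1+\varphi]$, and each later interval between consecutive points of $\varphi+\Z$, into $k_0$ equal \emph{layers}. Divide each layer into $J^2$ equal \emph{slots}. The arrows of a layer group the sites into connected \emph{clusters}. If the constant $k_0$ is large, comparison with a subcritical branching process shows that the number of marks in the cluster of a site has an exponential tail. So the expected number of marks before time $5t$ that lie in clusters with at least $J$ marks is at most $t^{-2}$.

A \emph{cell} $i$ is a slot together with a site or an oriented edge. Let $N_i$ be its number of marks. We bound both terms of
\[
\Var f=\E\Var(f\mid N)+\Var\E[f\mid N].
\]

The value of $f$, and the pivotality of each mark, depend only on the ordered lists of marks of the clusters. Given $N$, the marks are independent and uniform in their slots. Suppose that resampling the position of one mark changes $f$. Then this mark shares its slot with another mark of its cluster, and it is pivotal in one of its two positions. By the Efron--Stein inequality, the first term is at most the expected number of pivotal marks that share their slot in this way. Given the ordered lists, the times in a cluster are uniform order statistics in the layer. In a cluster with fewer than $J$ marks, a given mark thus shares its slot with probability at most $2/J$. The first term is therefore at most $2I/J+t^{-2}$.

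For the second term, write $N_i=\sum_{j\ge1}\chi_{i1}\cdots\chi_{ij}$, where the $\chi_{ij}$ are independent Bernoulli variables of parameters $\P(N_i\ge j\mid N_i\ge j-1)$. For $j\le J$ these parameters lie in $[cJ^{-3},1/2]$. Let $\tilde f$ be the conditional expectation of $f$ given all the $\chi_{ij}$ with $j\le J$. It is monotone in each of them, and it equals $\E[f\mid N]$ outside an event of probability $t^{-2}$. With $d_k=|\E[f\mid N_i=k]-\E[f\mid N_i=k-1]|$,
\[
\sum_j|\Cov(f,\chi_{ij})|\le\sum_{k\ge1}k\,\P(N_i\ge k)\,d_k\le2\sum_{k\ge1}k\,\P(N_i=k)\,d_k .
\]
The last sum is the expected number of pivotal marks in cell $i$. So the covariances add up to at most $2I$.

Each covariance is at most $2t^{-1/5}$. For cells after time $1+\varphi$ this follows from~\eqref{shift}. Earlier cells are independent of $f\circ\theta_u$ for $u\ge2$, so their covariances are at most $\beta_b(f)$. Now~\eqref{tal} gives $\Var\tilde f\le CI\log\log t/\log t$, which proves the lemma.
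\end{proof}

\subsection*{Second step}
We show that the hypothesis on $\beta_b$ holds once the process has run for a while. Let $\cU$ be an increasing family, let $I=[s_1,s_2]\subset[4\tau,4t]$, and put $I_r=[s_1-r,s_2+r]$. Let $f_{r,\varphi}(A)$ be the indicator that $\xi^A$ belongs to $\cU$ at some time of $I_r\cap(\varphi+\Z)$. Call $A$ \emph{undecided} if
\[
\inf_\varphi\E_af_{\tau,\varphi}(A)\ge\kappa
\qquad\text{and}\qquad
\P_{a+\alpha}(\xi^A\text{ visits $\cU$ during }I_{2\tau})<1-\kappa .
\]

\begin{lemma}\label{decide}
Let $\zeta$ be the process at level $a$ from any initial state. There is a deterministic $v\in[0,\tau]$ such that $\zeta_v$ is undecided with probability at most $\kappa$.
\end{lemma}

\begin{proof}
Fix $b\in[a+\alpha/2,a+\alpha]$. With $\avg$ denoting the average over $(r,\varphi)\in[\tau,2\tau]\times[0,1)$, set
\[
g(A)=\avg\E_bf_{r,\varphi}(A),\qquad
\dist(A,A')=\avg\E_b|f_{r,\varphi}(A)-f_{r,\varphi}(A')| .
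\]
This is a pseudometric, equal to $g(A')-g(A)$ when $A\subset A'$. Since $I_{r-u}\subset I_r\pm u\subset I_{r+u}$ and $\varphi$ is uniform, the Markov property gives
\begin{align}
|\E_bg(\xi^A_u)-g(A)|&\le u/\tau &&(0\le u\le\tau),\label{a1}\\
\avg\E_b|f_{r,\varphi}(A)-f_{r,\varphi}(A)\circ\theta_u|&\le2u/\tau+\E_b\dist(A,\xi^A_u)&&(u\le\tau\text{ an integer}).\label{a2}
\end{align}
In particular $|\cL_bg|\le1/\tau$.

Let $\iota(A)$ be the sum of $|g(A')-g(A)|$ over the jumps $A\to A'$, weighted by their rates at level $a$. Since $g$ is increasing and $b-a\ge\alpha/2$, we have $\cL_bg-\cL_ag\ge c\,\iota$. Dynkin's formula then gives $\E\int_0^{2\tau}\iota(\zeta_s)\,ds\le C$. Every jump is between comparable states. So, for $v$ uniform in $[0,\tau]$, the triangle inequality yields
\[
\E\dist(\zeta_v,\zeta_{v+u})\le Cu/\tau .
\]
Let $\xi$ start from $\zeta_v$ at level $b$, coupled so that $\xi_u\supset\zeta_{v+u}$. Then
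\[
\dist(\zeta_v,\xi_u)\le2\dist(\zeta_v,\zeta_{v+u})+g(\xi_u)-g(\zeta_v).
\]
By~\eqref{a1} and~\eqref{a2}, the expectation of $\beta_b(f_{r,\varphi}(A))$ evaluated at $A=\zeta_v$, averaged over $v,r,\varphi$ and $b$, is at most $CU/\tau\le t^{-2/5}$.

Fix $v,r,\varphi$ for which this bound holds. By Markov's inequality, with probability at least $1-\kappa$ the state $A=\zeta_v$ satisfies $\beta_b(f_{r,\varphi}(A))\le t^{-1/5}$ for a set of $b$ of measure at least $\alpha/4$.

Suppose that such an $A$ is undecided. Then $q(b)=\E_bf_{r,\varphi}(A)$ stays in $[\kappa,1-\kappa]$ for $b\in[a,a+\alpha]$. By Lemma~\ref{sharp}, $\log(q/(1-q))$ increases by at least $c\log t/\log\log t$ on this interval. This exceeds $2\log(1/\kappa)$, a contradiction.
\end{proof}

\subsection*{Third step}
We prove Proposition~\ref{relay}. Let $\cS$ be the family of the $A$ from which the process in $Q$, at level $a+\alpha$, meets $Y$ during $[8\tau,t+2\tau]$ with probability at least $1-\kappa$. Primes refer to the second relay.

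Start from $y\in Y$ at level $a$, and apply Lemma~\ref{decide} in $Q$ with $I=[10\tau,t]$ and $\cU=\{A:A\cap Y\ne\emptyset\}$. It gives a time $v(y)\le\tau$. With probability at least $\delta/2$, the conditional probability at that time of meeting $Y$ during $I$ is at least $\delta/2$. An infected site stays infected for one unit of time with probability at least $c$. The state at time $v(y)$ then satisfies the first condition for being undecided, so it is undecided or belongs to $\cS$. Hence
\begin{equation}\label{ignite}
\P_a\big(\xi^y_{v(y)}\in\cS\big)\ge\delta/4 .
\end{equation}

Next start from $A\in\cS$ at level $a+\alpha$, and apply Lemma~\ref{decide} in $W$ with $I=[8\tau,4t]$ and $\cU=\cS'$. With probability at least $1-2\kappa$, the conditional probability at time $v$ of meeting $Y$ during $[8\tau,t+2\tau]$ is at least $1/2$. From $Y$, the process can follow the link to some $y'\in Y'$, wait there for less than one unit of time, and use~\eqref{ignite} for the second relay. The wait lets it be in $\cS'$ at a time of any prescribed grid $\varphi+\Z$. All this has probability at least $c\delta^3\ge\kappa$. Therefore
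\begin{equation}\label{cycle}
\P_{a+2\alpha}\big(\xi^A\text{ visits $\cS'$ during }[6\tau,5t]\big)\ge1-4\kappa\qquad(A\in\cS).
\end{equation}

From now on the level is $a+2\alpha$. Let $\cR$ be the family of the $A$ from which the process in $Q$ visits $\cS$ during $[0,5t]$ with probability at least $1-\sqrt\kappa$. It contains $\cS$, which is nonempty by~\eqref{ignite}, and (i) follows.

Apply~\eqref{cycle} to the second relay, linked to itself in $Q'$. By Doob's inequality, the conditional probability of the event in~\eqref{cycle} stays above $1-\sqrt{\kappa'}$ at all times, except with probability $4\sqrt{\kappa'}$. When it does, the process returns to $\cS'$ after a time at least $6\tau'$, and stays in $\cR'$ meanwhile. So from $\cS'$ the process stays in $\cR'$ for a time $t/\delta$, except with probability $C\delta^{-2}\sqrt{\kappa'}\le C\delta^3$. Finally, from $A\in\cR$ it visits $\cS$ and then $\cS'$ by time $10t$, except with probability $\sqrt\kappa+4\kappa$. This proves (ii). \qed

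\section{Long crossings imply long lifetimes}\label{S4}

In this section $L$ is large and $m=m(L)$. The network $V$ has at most $L^D$ sites, and $h:V\to\Z$ changes by at most one along each edge.

\begin{prop}\label{life}
Suppose that the process at level $a$, started from a site of $\{h=0\}$, reaches $\{h=L\}$ with probability $\rho\ge1/L$. Then $\P_{a+3\alpha}(\xi^V_{2^{m-2}}\ne\emptyset)\ge\rho/2$.
\end{prop}

A \emph{slab} is a set $\Sigma=\{i\le h\le j\}$ with $i<j$, and its width is $j-i$. A \emph{crossing} is an infection path in $\Sigma$ from the bottom $\{h=i\}$ to the top $\{h=j\}$. Set
\[
\Phi_b(\Sigma,t)=-\log\P_b(\Sigma\text{ has no crossing during }[0,t]).
\]

\subsection*{First step}
We compare $\Phi$ with the size of cuts. A \emph{cut} is a set of arrows, depending on the marks and on independent auxiliary randomness, that contains an arrow of every crossing during $[0,t]$. It is \emph{forward} if the membership of an arrow at time $s$ does not depend on the marks after $s$. It is \emph{backward} if it does not depend on the marks before $s$.

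\begin{lemma}\label{cuts}
Let $0\le b<b+\eta\le1$.
\begin{enumerate}
\item[(a)] Any cut $\cK$ at level $b+\eta$ satisfies $\Phi_b(\Sigma,t)\le C\eta^{-1}\E|\cK|$.
\item[(b)] At level $b$ there are a forward cut and a backward cut, each of expected size at most $C\eta^{-2}\Phi_{b+\eta}(\Sigma,t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Level $b$ is obtained from level $b+\eta$ by adding recovery marks and deleting each arrow with probability $1-e^{-\eta}$. By Jensen's inequality, all of $\cK$ is deleted with probability at least $(1-e^{-\eta})^{\E|\cK|}$. This gives (a).

For (b), consider the process in $\Sigma$ at level $b+\eta$ that starts from the bottom and keeps the bottom permanently infected. Let $q_s(A)$ be the probability that, from state $A$ at time $s$, it avoids the top until time $t$. Conditioned on avoiding the top, it is a Markov chain $\hat\xi$. A jump $A\to A'$ of rate $\gamma$ now has rate $\gamma x$, where $x=q_s(A')/q_s(A)$. With $\psi(x)=x\log x-x+1$, the drift of $\log q_s(\hat\xi_s)$ is $\sum\gamma\psi(x)$, the sum being over the types of marks. Hence
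\begin{equation}\label{entropy}
\Phi_{b+\eta}(\Sigma,t)=\E\int_0^t\sum\gamma\,\psi(x)\,ds .
\end{equation}

Build $\hat\xi$ from the marks at level $b$. Thin them when their rate exceeds $\gamma x$, and add extra jumps when it is below $\gamma x$. Arrows are discarded at rate $\gamma(e^{-\eta}-x)_+$, and extra recoveries occur at rate $\gamma(x-e^\eta)_+$. Both rates are at most $C\eta^{-2}\gamma\psi(x)$.

Put the discarded arrows in $\cK$. For each extra recovery, also put in $\cK$ the arrows that leave its site from then until the next recovery mark there. Their expected number is bounded, so~\eqref{entropy} gives the bound on $\E|\cK|$.

If a path from the bottom avoids $\cK$, then by induction each of its arrows joins two sites of $\hat\xi$. Such a path cannot reach the top. Thus $\cK$ is a forward cut. Self-duality, with top and bottom exchanged, gives a backward cut.
\end{proof}

\subsection*{Second step}
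We find relays unless some thinner slab is much easier to cross. In a slab $\Sigma$ of width $\ell\ge4m$, take $4m$ consecutive \emph{subslabs} of width $\lfloor\ell/4m\rfloor$. Call them $\Sigma_{j,1},\dots,\Sigma_{j,4}$, for $1\le j\le m$, in increasing order of height. The slabs $Q_j=\Sigma_{j,1}\cup\Sigma_{j,2}\cup\Sigma_{j,3}$ are disjoint. Set $\eta=1/\log L$.

\begin{lemma}\label{alt}
Let $t\ge L^{1/3}$ and $\delta=\delta(t)$. At least one of the following holds.
\begin{enumerate}
\item[(A)] There are $t$-relays $(Q_j,Y_j)$, $1\le j\le m$, at level $b+\eta$, each linked in $V$ to all the others.
\item[(B)] For some subslab $\Sigma'$ and some $t'\in\{t,2\delta t\}$,
\[
\Phi_{b+2\eta}(\Sigma',t')/t'^2\ge\delta^{-1/2}\,\Phi_b(\Sigma,t)/t^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We work at level $b+\eta$. Put $W_{jj}=Q_j$, and $W_{jk}=V$ for $j<k$. Start from $Y_j^+=\Sigma_{j,1}$ and $Y_j^-=\Sigma_{j,3}$. Remove sites one at a time, as long as one of the following rules applies.
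\begin{itemize}
\item Remove $y$ from $Y_j^+$ if, for some $k\ge j$, the process from $y$ in $W_{jk}$ meets the current $Y_k^-$ during $[\delta t,t]$ with probability less than $\delta$.
\item Remove $z$ from $Y_k^-$ if, for some $j\le k$, the process from $z$ in $W_{jk}$ meets the current $Y_j^+$ during $[\delta t,t]$ with probability less than $\delta$.
\end{itemize}
This procedure is deterministic. If all the final sets are nonempty, then (A) holds with $Y_j=Y_j^+\cup Y_j^-$, each link taking at most two moves. If one of them is empty, then so are $Y_1^+$ and $Y_m^-$, and hence all of them. Assume this second case.

For $y\in\Sigma_{j,1}$, let $E(y,s)$ be the unlikely event that caused the removal of $y$, with the process started at time $s$. It depends on the marks after $s$. For $z\in\Sigma_{k,3}$, define $E(z,s)$ in the same way with the dual process. It depends on the marks before $s$, and by self-duality it also has probability less than $\delta$.

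Using Lemma~\ref{cuts}(b), let $\cK$ consist of the following arrows, for all $j$:
\begin{itemize}
\item those of a forward cut of $\Sigma_{j,1}$ whose head $(y,s)$ satisfies $E(y,s)$;
\item those of a backward cut of $\Sigma_{j,3}$ whose tail $(z,s)$ satisfies $E(z,s)$;
\item those of a cut of $\Sigma_{j,2}$ for each time interval $[i\delta t,(i+2)\delta t]$, $0\le i\le1/\delta$.
\end{itemize}
By the strong Markov property, forward or backward in time, the first two selections keep at most a fraction $\delta$ of the expected size.

We claim that $\cK$ is a cut of $\Sigma$. Take a crossing of $\Sigma$ with no arrow of the third kind. It contains crossings of $Q_1,\dots,Q_m$ in this order. The crossing of $Q_j$ contains, in order, crossings of its three subslabs, and the middle one lasts at least $\delta t$. Let $(y_j,s_j)$ be the head of an arrow of the forward cut on the first one. Let $(z_j,s_j')$ be the tail of an arrow of the backward cut on the third one.

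Among the $2m$ sites $y_j,z_j$, consider the one that was removed first. Suppose that it is $y_j$, removed because of $k\ge j$. At that moment $z_k$ was still in $Y_k^-$. The crossing goes from $(y_j,s_j)$ to $(z_k,s'_k)$ inside $W_{jk}$, and $\delta t\le s_k'-s_j\le t$. So $E(y_j,s_j)$ occurs, and the crossing meets $\cK$. The case where some $z_k$ was removed first is symmetric. This proves the claim.

Lemma~\ref{cuts} now gives, with maxima over the subslabs,
\[
\Phi_b(\Sigma,t)\le Cm\eta^{-3}\Big(\delta\max\Phi_{b+2\eta}(\Sigma',t)+\delta^{-1}\max\Phi_{b+2\eta}(\Sigma',2\delta t)\Big).
\]
Divide by $t^2$. Since $t\ge L^{1/3}$, we have $m\eta^{-3}=o(\delta^{-1/2})$, and (B) follows.
\end{proof}

\subsection*{Third step}
We prove Proposition~\ref{life}. If, with probability at least $\rho/2$, the process first reaches $\{h=L\}$ after time $2^m$, there is nothing to prove. So assume that $\{0\le h\le L\}$ is crossed during $[0,2^m]$ with probability at least $1/(2L)$.

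The $m$ subslabs $\Sigma_{j,1}$ of a slab are disjoint, so they are crossed independently. Consequently,
\begin{equation}\label{root}
\text{if $\Sigma$ is crossed with probability at least $e^{-m/3}$, some subslab has $\Phi\ge1$.}
\end{equation}
Call $(\Sigma,t,b)$ a \emph{stage} if $\Sigma$ has width at least $\sqrt L$, $t\le2^m$ and $\Phi_b(\Sigma,t)\ge1$. By~\eqref{root} there is a stage with $b=a$. At any stage, the speed bound gives $t\ge L^{1/3}$, and so $|V|\le t^{3D}$. Forbidding all arrows shows that $\Phi_b(\Sigma,t)\le C_*|V|t$ for a constant $C_*$. Hence
\[
\Theta=\log\big(C_*|V|t^2/\Phi_b(\Sigma,t)\big)
\qquad\text{satisfies}\qquad
1\le\Theta\le C\log t\le Cm .
\]

Suppose that (B) holds at a stage. Then $\Phi_{b+2\eta}(\Sigma',t')\ge\delta^2$, so $\Sigma'$ is crossed by time $t'$ with probability at least $\delta^2/2\ge e^{-m/3}$. We move to $(\Sigma',t',b+2\eta)$. If its value of $\Phi$ is less than $1$, we also replace $\Sigma'$ by a subslab given by~\eqref{root}.

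This move decreases $\Theta$ by at least $\frac12\log(1/\delta)\ge c\,\Theta/\log^2m$. So there are at most $C\log^3m$ moves. Together they divide the width by at most $\exp(C\log^4m)=L^{o(1)}$, and raise the level by $o(1)$. Every move therefore leads to a stage, and we arrive at a stage where (A) holds with $b+\eta\le a+\alpha$.

Let $\cR_1,\dots,\cR_m$ be given by Proposition~\ref{relay}, and work at level $a+3\alpha$. Note that $10m\delta\le1$. Start from a state in $\bigcap_j\cR_j$. The processes in the $Q_j$ are independent, and each lies in $\cR_j$ throughout $[10t,10mt]$ with probability at least $1/2$. So, except with probability $2^{-m}$, the process in $V$ lies in $\bigcup_j\cR_j$ at all the times $10it$ with $0\le i<m$. From any state of this union, it lies in $\bigcap_j\cR_j$ a time $10t$ later with probability at least $1-m\delta\ge1/2$.

The process thus returns to $\bigcap_j\cR_j$, after a time at least $10t$, except with probability $2^{1-m}$. Started from $V$, it makes $2^{m-2}$ such returns with probability at least $1/2$. \qed

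\section{Networks of polynomial growth}\label{S5}

In this section we prove Theorems~\ref{T1} and~\ref{T2}. Survival probabilities are indexed by the level when a level is specified.

\subsection*{First step}
We show that the root is a relay at all large time scales.

\begin{lemma}\label{return}
Let $G$ be a connected network of polynomial growth on which the process survives at level $0$. There are finite sets $Q_k$ such that
\[
\lim_{k\to\infty}\ \liminf_{s\to\infty}\ \P_{5\alpha}\big(\xi^{Q_k}_s\cap Q_k\ne\emptyset\big)=1 .
\]
In particular, the process survives strongly at level $5\alpha$.
\end{lemma}

\begin{proof}
Let $\rho=\rho_0(o)>0$. For large $t$, let $L$ be the smallest integer with $2^{m(L)-2}\ge t$, and let $Q=B(o,L)$. Then $\log L\le C(\log\log t)^5$.

Let $V$ be the set of sites that the level $0$ process in $Q$, started from $o$, infects with probability at least $\rho/(2|Q|)$. With probability at least $\rho/2$, this process reaches distance $L$ and never leaves $V$. Apply Proposition~\ref{life} to $V$, with $h$ the distance from $o$. It shows that, at level $3\alpha$, the process in $V$ from some site of $V$ is alive at time $t$ with probability at least $\rho/(4|Q|)$.

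By the strong Markov property, the process in $Q$ from $o$ is then alive at time $t/2$ with probability at least $\rho^2/(8|Q|^2)$. So it contains some fixed site $z$ at that time with probability at least $\rho^2/(8|Q|^3)$. By self-duality it contains $o$ at time $t$ with probability at least $L^{-7D}\ge\delta(t)$. Thus $(Q,\{o\})$ is a $t$-relay at level $3\alpha$.

Let $Q_k$ and $\cR_k$ correspond to $t=2^k$. Consecutive relays are linked in both directions, since they have the same set $Y$. Fix a large $k$. For large $s$, choose $j$ with $100\cdot2^j\le s<200\cdot2^j$. By Proposition~\ref{relay}, the process at level $5\alpha$ can go from $\cR_k$ up to $\cR_j$ in time less than $10\cdot2^j$, and back down in time less than $20\cdot2^j$. In between, it can stay in $\cR_j$ for the rest of the time $s$. Hence
\[
\P_{5\alpha}\big(\xi^{Q_k}_s\in\cR_k\big)\ge1-3\sum_{i\ge k}\delta(2^i).
\]
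The series converges, and every member of $\cR_k$ meets $Q_k$.
\end{proof}

\subsection*{Second step}
We rule out a surviving part that escapes all the relays.

\begin{lemma}\label{best}
If the process survives strongly at level $a$ on a connected network, then $\rho^s_{a+\alpha}(x)\ge1-e^{-\alpha/2}$ for some site $x$.
\end{lemma}

\begin{proof}
The function $g=\rho^s_a$ is increasing, subadditive and satisfies $\cL_ag=0$. So each jump changes it by at most $g_*=\sup_xg(x)>0$. For $0\le u\le\alpha$ we have $e^\alpha(1-e^{-u})\ge u\ge e^{-\alpha}(e^u-1)$. It follows that $\cL_{a+\alpha}e^{-\alpha g/g_*}\le0$.

Start at level $a+\alpha$ from a site with $g(x)\ge g_*/2$. By the supermartingale property, $g(\xi_t)\to0$ with probability at most $e^{-\alpha/2}$. Otherwise $\rho^s_{a+\alpha}(\xi_t)\ge g(\xi_t)$ does not tend to $0$, and L\'evy's zero-one law gives strong survival.
\end{proof}

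\begin{proof}[Proof of Theorem~\ref{T1}]
Take $\lambda_0=\lambda$ and $\alpha$ with $\lambda e^{12\alpha}\le\lambda'$. Let
\[
N=\{x:\rho^s_{6\alpha}(x)<1-e^{-\alpha/2}\}.
\]
Couple the processes from $A$ at levels $0$ and $6\alpha$. If the upper one does not survive strongly, then by L\'evy's law it eventually stays in $N$, and so does the lower one.

Suppose that, with positive probability, this happens and the lower process survives. Then the process at level $0$ survives in some connected component of $N$, which has polynomial growth. Lemmas~\ref{return} and~\ref{best}, applied to that component, give a site $x\in N$ with $\rho^s_{6\alpha}(x)\ge1-e^{-\alpha/2}$. This contradicts the definition of $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
By left-continuity and Theorem~\ref{T1}, $\rho_\lambda=\rho^s_\lambda$. We may assume that this function is not zero. Left-continuity then gives $\lambda>\lambda_1$, so Lemma~\ref{return} applies at $\lambda$. We conclude by the usual duality argument~\cite{Lig,SS}.

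It suffices to show that $\P(\xi^A_s\cap B\ne\emptyset)\to\rho_\lambda(A)\rho_\lambda(B)$ for finite $A$ and $B$. The upper bound follows by cutting at time $s/2$. For the lower bound, run the process from $A\times\{0\}$ and the dual from $B\times\{s\}$ until each covers $Q_k$. The probability that both do so within a time $u<s/2$ tends to at least $\rho^s_\lambda(A)\rho^s_\lambda(B)$ as $u\to\infty$. The marks between these two covering times are fresh. Let $s$, $u$ and $k$ tend to infinity, in this order, and use Lemma~\ref{return}.
\end{proof}

\section{Independent environments: linking the relays}\label{S6}

We now take the setting of Theorem~\ref{T3}. Distances and balls refer to the supremum norm, and $B_L=B(0,L)$. Choose $p_0<p$, $\lambda_0$ and $\alpha$ such that $\lambda=\lambda_0e^{10\alpha}$ and the averaged survival probability $\rho$ at density $p_0$ and level $0$ is positive. In the bond model we may take $p_0$ above the percolation threshold. Let $\cC_\infty$ be the infinite open cluster, which is $\Zd$ in the site model. Write $\mathbf P_p$ for the law of the environment.

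\begin{prop}\label{blocks}
For each $\eps>0$ there are $L$, $T_0$, and increasing families $\cR_i$, $i\in\Zd$, determined in a translation-covariant way by the environment in $B(Li,3L)$, such that each $i$ is \emph{good} with $\mathbf P_p$-probability at least $1-\eps$. Here good means:
\begin{enumerate}
\item[(G1)] from every $A\in\cR_i$, the process in $B(Li,5L)$ at level $5\alpha$ lies at time $T_0$ in all the $\cR_j$ with $\|j-i\|_1\le1$, with probability at least $1-\eps$;
\item[(G2)] some open cluster $\cC_i$ of $B(Li,5L)$ belongs to $\cR_i$, meets every member of $\cR_i$, and contains every site of $B(Li,L)$ that is joined by an open path to the outside of $B(Li,2L)$.
\end{enumerate}
\end{prop}

Until the end of the second step, the level is $3\alpha$. Consider the process in $B_L$ started from $B_L$, averaged over $\mathbf P_{p_0}$. Let $t(L)$ be the time at which it is alive with probability exactly $\rho^2/8$. This time is non-decreasing in $L$. With $\mathbf P_{p_0}$-probability at least $\rho/2$, the survival probability at level $0$ is at least $\rho/2$. So Proposition~\ref{life} gives the first of the bounds
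\begin{equation}\label{tL}
2^{m(L)-2}\le t(L)\le e^{CL^d}.
\end{equation}
The second holds because the process in $B_L$ dies in each unit of time with probability at least $e^{-CL^d}$.

\subsection*{First step}
We show that relays are dense. Call $x$ a \emph{port} if the process from $x$ in $B(x,2L)$ is alive at time $t(L)$ with probability at least $L^{-d-1}$.

\begin{lemma}\label{ports}
There is $\gamma>0$ such that, with $\ell=\lfloor L^{1-\gamma}\rfloor$ and with $\mathbf P_p$-probability tending to $1$, every site of $B_{2L}$ is within distance $3\ell$ of a port.
\end{lemma}

\begin{proof}
Let $F_r$ be the increasing event that $B_r$ contains a port. The definition of $t(L)$ gives $\mathbf P_{p_0}(F_L)\ge\rho^2/16$. Hence $\mathbf P_{p_0}(F_\ell)\ge cL^{-\gamma d}$.

Let $U=\lfloor\sqrt\ell\rfloor$. The translates of $F_r$ by $e_1,\dots,Ue_1$ lie between $F_{r-U}$ and $F_{r+U}$. For each density $p'$, the average of $\mathbf P_{p'}(F_{r+U}\setminus F_{r-U})$ over $r\in[\ell,2\ell]$ is at most $2U/\ell$. So there is an $r$ for which this probability is at most $4U/\ell$ for half of the $p'\in[p_0,p]$.

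For those $p'$, we apply~\eqref{shift}, \eqref{tal} and Russo's formula. They show that the logarithm of $\mathbf P_{p'}(F_r)/\mathbf P_{p'}(F_r^c)$ has derivative at least $c\log\ell$. Thus $\mathbf P_p(F_{2\ell}^c)\le CL^{\gamma d}\ell^{-c'}$, where $c'>0$ does not depend on $\gamma$. For small $\gamma$, a union bound over $CL^{\gamma d}$ translates concludes.
\end{proof}

\subsection*{Second step}
We bound the cost of going from one given site to another. Put $T=t(7\ell)$. By~\eqref{tL}, $\log T$ exceeds every power of $\log L$.

\begin{lemma}\label{links}
With $\mathbf P_p$-probability tending to $1$, for all $x,y\in\cC_\infty\cap B_{3L}$ with $|x-y|\le7\ell$, the process from $x$ in $B_{4L}$ infects $y$ by time $T^2$ with probability at least $T^{-\log^4L}$.
\end{lemma}

\begin{proof}
Call a pair $(y,z)$ \emph{cheap} if the process from $y$ in $B(y,14\ell)$ infects $z$ by time $T$ with probability at least $T^{-2}$. A \emph{chain} is a sequence of sites in which each consecutive pair is cheap or is an edge of $\Zd$, open or not.

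Fix $x$ and $r\le7\ell$, and let $B=B(x,r)$. Let $\Gamma$ be one of the $d2^d$ orthants of the faces of $B$. On average over the environment, the process from $x$ survives with probability at least $\rho$, and the process in $B$ is alive at time $T$ with probability at most $\rho^2/8$ at density $p_0$. By symmetry and monotonicity in the density, it reaches $\Gamma$ inside $B$ by time $T$ with averaged probability at least $c_1=\rho/(d2^{d+1})$.

We explore $B$ from $X_0=\{x\}$. Let $\partial X_j$ be the set of sites of $B\setminus X_j$ adjacent in $\Zd$ to $X_j$. Take a new independent set of marks on $[0,T]$. Form $X_{j+1}$ by adding to $X_j$ all the sites reached from $\partial X_j\times[0,T]$ by infection paths in $B\setminus X_j$, including $\partial X_j$ itself.

Finding $X_j$ reveals only the sites of $X_j$ and the edges that touch it. The environment inside $B\setminus X_j$ is therefore fresh. Complete it by an independent copy on the rest of $B$. With conditional probability at least $c_1$, a path then goes from $(x,0)$ to $\Gamma$. If $X_j$ misses $\Gamma$, the part of this path after its last visit to $X_j$ shows that $X_{j+1}$ meets $\Gamma$. So $X_k$ meets $\Gamma$ for $k=\lceil\log^2L\rceil$, except with probability $(1-c_1)^k$.

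Suppose that $(y,z)$ is not cheap. For each integer $i$, the probability of a path in $B$ from $\{y\}\times[i,i+1]$ to $z$ by time $T$ is at most $CT^{-2}$. To see this, forbid recovery marks at $y$ during $[i,i+1]$, which has probability at least $c$. So the exploration joins only cheap pairs, except with probability $Ck|B|^2/T$.

By a union bound, with $\mathbf P_p$-probability tending to $1$ the following holds for all $x\in B_{4L}$, all $r$ and all $\Gamma$: a chain of at most $2k$ steps goes from $x$ to $\Gamma$ in $B(x,r)$.

Now we steer towards $y$. Let $v$ be the vector from the current site to $y$. If $|v|\ge d$, take $r=\lfloor|v|/d\rfloor$. Choose the face given by the largest coordinate of $v$, and the orthant given by the signs of $v$. Moving to it decreases $\|v\|_2^2$ by at least $2r|v|-dr^2\ge\|v\|_2^2/(2d^2)$. After $C\log L$ such moves we finish along edges. This gives a chain from $x$ to $y$ with at most $C\log^3L$ steps, within distance $C\ell$ of $x$.

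In the bond model we use two standard facts, valid in $B_{4L}$ with probability tending to $1$. Finite clusters have diameter at most $\log^2L$~\cite[Chapter~8]{Gri}. Sites of $\cC_\infty$ at distance at most $\log^6L$ are joined by an open path of length at most $\log^7L$~\cite{AP}. Between consecutive visits to $\cC_\infty$, the chain either makes a cheap step or moves by at most $C\log^5L$. In the second case we substitute such an open path.

The infection crosses an open edge in unit time with probability at least $c$. The strong Markov property finishes the proof.
\end{proof}

\subsection*{Third step}
We prove Proposition~\ref{blocks}. There are arbitrarily large $L$ such that
\begin{equation}\label{scale}
\log t(L)\ge\log^7L\cdot\log t(7\ell).
\end{equation}
Otherwise, iterating the opposite inequality $C\log\log L$ times would give $\log\log t(L)\le C(\log\log L)^2$, which contradicts~\eqref{tL}. Take such an $L$ and put $t=2t(L)$. By~\eqref{tL} and~\eqref{scale},
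\[
\log(1/\delta(t))\ge c\log^5L\cdot\log T .
\]

Let $x$ be a port, and let $Q_x$ be its open cluster in $B(x,2L)$. By self-duality, as in Lemma~\ref{return}, the process from $x$ in $Q_x$ contains $x$ at time $t$ with probability at least $L^{-C}$. So $(Q_x,\{x\})$ is a $t$-relay. A cluster of diameter $\log^2L$ cannot keep the infection until time $t(L)$ with probability $L^{-d-1}$. So, with probability tending to $1$, all the ports of $B_{3L}$ lie in $\cC_\infty$. By Lemma~\ref{links}, any two of them near $B_{2L}$ and within distance $7\ell$ are then linked in $B_{5L}$.

Let $x_i$ be the first port of $B(Li,3\ell)$ in lexicographic order, and let $\cR_i$ be its family from Proposition~\ref{relay}. If there is no such port, $i$ is not good. By Lemma~\ref{ports}, $x_0$ is joined to each $x_j$ with $\|j\|_1\le1$ by a sequence of exactly $L$ links, repetitions being allowed. With $T_0=10Lt$, property (G1) thus holds with error at most $(2d+1)L\delta(t)$, which tends to $0$.

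For (G2), take for $\cC_0$ the open cluster of $x_0$ in $B_{5L}$. It contains $Q_{x_0}$, so it belongs to $\cR_0$ and meets each of its members. With probability tending to $1$, a site of $B_L$ joined to the outside of $B_{2L}$ lies in $\cC_\infty$. It is then joined to $x_0$ in $B_{5L}$ by Lemmas~\ref{ports} and~\ref{links}. \qed

\section{The shape theorem}\label{S7}

We work at level $5\alpha$, and $\P$ includes the average over the environment. We say that events hold \emph{with overwhelming probability} (w.o.p.) if they fail with probability $o(n^{-j})$ for every $j$. Set $r=\lfloor n^{1/(2d)}\rfloor$. An infection path is \emph{long} if its endpoints are at distance at least $r$.

\subsection*{First step}
We show that long paths can be glued.

\begin{lemma}\label{glue}
There is $C_0$ such that, w.o.p., the following hold in $B_{n^5}\times[-n^5,n^5]$.
\begin{enumerate}
\item[(a)] Every set $B(x,2r)\times[s,s+C_0r]$ contains a long path.
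\item[(b)] Suppose that a long path ends at $(x,u)$ and another starts at $(y,u')$, with $u'-u\ge C_0(|x-y|+r)$. Then some infection path goes from the start of the first to the end of the second.
\end{enumerate}
\end{lemma}

\begin{proof}
We apply Proposition~\ref{blocks} with $\eps$ small, and identify each $i\in\Zd$ with the cube of side $L$ centered at $Li$, which we call a block. Let $k=\lfloor r^{1/5}\rfloor$.

By~\cite{LSS}, the good blocks contain an independent site percolation of density close to $1$. Let $\cG$ be its infinite cluster. By Peierls' argument and~\cite{AP}, w.o.p.\ in the region considered:
\begin{itemize}
\item the components of the complement of $\cG$ have diameter at most $k$;
\item any $i,j\in\cG$ are joined in $\cG$ by a path of length at most $C(|i-j|+k)$;
\item finite open clusters have diameter at most $k$.
\end{itemize}
Fix such an environment. For each $i\in\cG$, choose a self-avoiding path $\pi^i$ of $k$ blocks of $\cG$ starting at $i$.

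Consider the process from any fixed initial condition, and call $(i,l)$ \emph{occupied} if $\xi_{lT_0}\in\cR_i$. Apply~\cite{LSS} to (G1), one time layer after another. This gives an independent field of open points of density close to $1$ on $\cG\times\Z$, each layer being independent of the past, such that occupation propagates along open oriented paths. These paths move by at most one block at each step.

Let $\pi$ be a self-avoiding path of $N\ge k$ blocks, and consider the strip $\pi\times\Z$. Call a point \emph{anchored} if it is the midpoint of an open path of duration $2k$ in the strip. The classical contour estimates for oriented percolation of high density~\cite{Dur,DS} give, w.o.p.\ in any region of polynomial size:
\begin{enumerate}
\item[(O1)] in every horizontal or vertical segment of $k$ points, at least three quarters are anchored;
\item[(O2)] every open path of duration $k$ leads to all anchored points at least $CN$ steps later.
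\end{enumerate}
For (O2), each corridor of width $k/100$ and speed $\pm1/2$ is traversed by an open path. Every path of duration $k$ crosses one of these paths, and they cross one another.

Two strips that share a block have, by (O1), a common anchored point above it in every time interval of length $k$. Let $i,j\in\cG$. Use in turn $\pi^i$, a shortest path from $i$ to $j$, and $\pi^j$, going through a third block if $|i-j|<k$. We obtain, w.o.p.:
\begin{enumerate}
\item[($*$)] if an open path of duration $k$ in $\pi^i\times\Z$ is occupied, then from $C(|i-j|+k)$ steps later on, at least three quarters of $\pi^j$ is occupied at each step.
\end{enumerate}

For (a), start from the full configuration in $B(x,r/2)$, and take $i\in\cG$ within $k$ blocks of $x$. By (O1), an open path of duration $k$ in $\pi^i\times\Z$ is occupied. By ($*$), the process leaves $B(x,2r)$ within time $Cr$. A union bound over $x$ and integer starting times gives (a).

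For (b), fix a starting point $(x_0,s)$ with $x_0\in\cC_\infty$, and make the following \emph{attempts}. Wait until the process contains a site of a block $i\in\cG$. By (G2), with probability at least $c$ it covers $\cC_i$ at a multiple of $T_0$ at most $2T_0$ later. With probability at least $1/2$, an open path of duration $k$ in $\pi^i\times\Z$ then starts from that point. The outcome is known after a time $(k+2)T_0$. In case of failure, start again.

W.o.p.\ the first $k$ attempts do not all fail. By the speed bound, w.o.p.\ the radius of the process grows by at most $Ck$ during each attempt. It grows by at most $Ck$ during each wait, since the process then stays outside $\cG$. As $Ck^2<r/2$, w.o.p.\ the process cannot leave $B(x_0,r/2)$ before an attempt has succeeded. The same holds for the dual process from a fixed point $(y_0,s')$.

Suppose that the process has left $B(x_0,r/2)$ by time $u$, that the dual has left $B(y_0,r/2)$ by time $u'$, and that $u'-u\ge C(|x_0-y_0|+r)$. Take $j\in\cG$ within $k$ blocks of $y_0$. By ($*$), there is an $l$ such that the process at time $lT_0$ and the dual at time $(l+1)T_0$ both meet $\cC_i$, for at least $k/2$ blocks $i$ of $\pi^j$. For each fixed $l$, the marks between these two times are independent of this event. Among those blocks, $ck$ have disjoint boxes $B(Li,5L)$, and each of them joins the process to the dual with probability at least $c$. A union bound over $l$ shows that, w.o.p., $(x_0,s)$ is joined to $(y_0,s')$.

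By Mecke's formula, this holds w.o.p.\ simultaneously for all heads $(x_0,s)$ and tails $(y_0,s')$ of arrows in the region. We apply it to the last portion of displacement $r$ of the first path, and to the first such portion of the second path. This proves (b).
\end{proof}

\subsection*{Second step}
We construct the norm. Fix $z\in\mathbb R^d\setminus\{0\}$, on which constants may now depend, and let $z_n=\lfloor nz\rfloor$. Let $\sigma_n(x,s)$ be the least $u$ such that a path in $B(x,C_1n)$ goes from $B(x,2r)$ to $B(x+z_n,2r)$ during $[s,s+u]$. We truncate it at $2C_0|z|n$. By Lemma~\ref{glue} and the speed bound, if $C_1$ is large then w.o.p.\ neither restriction has any effect. Put $\sigma_n=\sigma_n(0,0)$ and $a_n=\E\sigma_n/n$.

Let $n^2\le N\le n^4$ and $q=\lfloor N/n\rfloor$. Define stopping times by $s_0=0$ and
\[
s_{j+1}=s_j+\sigma_n(jz_n,s_j)+5C_0r .
\]
W.o.p.\ the $q$ successive optimal paths can be glued. One more gluing, with a path from Lemma~\ref{glue}(a) near $z_N$, gives $\sigma_N\le s_q+C(n+N/n)$.

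Given the environment, the variables $\sigma_n(jz_n,s_j)$ are independent and bounded by $Cn$. Their conditional means form a sequence with bounded range of dependence and expectation $na_n$. Applying Hoeffding's inequality twice, we get
\begin{equation}\label{subadd}
\sigma_N\le N\big(a_n+Cn^{-1/3}\big)\quad\text{w.o.p.}
\end{equation}
Hence $a_N\le a_n+Cn^{-1/3}$ for $n^2\le N\le n^4$. By repeatedly taking square roots of $N$, this extends to all $N\ge n^2$, with a larger $C$. So $a_n$ converges to a limit $\mu(z)$. Taking $n=\lfloor\sqrt N\rfloor$ in~\eqref{subadd} gives, for every $\eps>0$,
\begin{equation}\label{upper}
\sigma_N\le(\mu(z)+\eps)N\quad\text{w.o.p.}
\end{equation}
Since $\sigma_N/N$ is bounded and its mean tends to $\mu(z)$, it converges to $\mu(z)$ in probability.

By gluing, moving the two end balls or changing their radii by $o(n)$ changes $\sigma_n$ by $o(n)$. So $\mu$ is positively homogeneous and, again by gluing, subadditive. It is symmetric by reflection and positive by the speed bound. Thus $\mu$ is a norm.

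\subsection*{Third step}
We prove Theorem~\ref{T3}, starting with the inner bound. A surviving process visits infinitely many sites, and the components of the complement of $\cG$ are finite. So it visits blocks of $\cG$ at arbitrarily large times. After each such visit, with probability at least $c$ it occupies an infinite open path that advances with speed at least $1/2$ along a self-avoiding path of $\cG$. By L\'evy's zero-one law, almost surely on survival the process leaves $B_R$ by time $O(R^d)$. For large $n$, it thus contains a long path from $(0,0)$ that ends in $B_r$ at a time $O(\sqrt n)$.

Let $z\ne0$ be rational with $\mu(z)<1$. By~\eqref{upper} and the Borel--Cantelli lemma, for all large $n$ some path goes from $B(0,2r)$ to $B(z_n,2r)$ during $[n^{2/3},n]$. Gluing the two paths shows that $H_n$ meets $B(z_n,2r)$. This is the inner bound.

For the outer bound, fix a small $\eps>0$ and cut space-time into cubes of side $\lfloor\eps n\rfloor$. Call a cube \emph{fast} if some path starting in it covers a $\mu$-distance $n$ within time $(1-C_2\eps)n$. Such a path can be glued at both ends to paths from Lemma~\ref{glue}(a), at a cost $C\eps n$. It then realizes a passage in one of the directions of a fixed finite $\eps$-net of $\{\mu=1\}$. If $C_2$ is large, that passage takes time at most $(1-\eps)n$. By the convergence in probability above, the probability $f_n$ that a cube is fast therefore tends to $0$.

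Suppose that $H_t$ contains a site $y$ with $\mu(y)\ge(1+C_3\eps)t$. Cut a path to $y$ into pieces, each stopped when it has covered a $\mu$-distance $n$. List the spatial positions of the cubes in which the pieces start, and erase the loops from this list. If $C_3$ and $t$ are large, at least
\[
q=\Big\lceil\frac{t}{(1-\eps)(1-C_2\eps)n}\Big\rceil
\]
pieces remain. Their durations add up to at most $t$, so at least $\eps q$ of the first $q$ start in fast cubes.

There are at most $C_\eps^q$ choices for the $q$ cubes and for the fast ones among them. The spatial positions are distinct. So $c_\eps q$ of the fast cubes depend on disjoint regions of $\Zd$, and are independent. The event thus has probability at most $(C_\eps f_n^{c_\eps})^q$, where $c_\eps$ and $C_\eps$ do not depend on $n$. For a fixed large $n$, this is summable over integer $t$. The Borel--Cantelli lemma gives the outer bound, and Theorem~\ref{T3} follows after undoing the time change. \qed

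\end{document}
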